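\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\supp}{supp}

\title[Degenerate Oscillatory Integrals and Maximal Estimates]{Degenerate Oscillatory Integrals and Sharp Maximal Estimates for Averages over Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study maximal averages over an arbitrary smooth hypersurface in $\R^{n+1}$, $n\ge2$, weighted by a power $|K|^\gamma$ of the Gaussian curvature. They are bounded on $L^p$ for all such hypersurfaces exactly when $p>\max\{\frac{n+1}n,\frac1{n\gamma}\}$. Thus $\gamma=\frac1{n+1}$ is the least power that restores the range of the spherical maximal theorem. As an application we obtain a sharp form of a theorem of Sogge and Stein: if $K$ vanishes to order at most $m$, the unweighted maximal operator is bounded for $p>1+\frac{m+1}n$. Smoothing estimates in $L^q$ are also given.
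\end{abstract}
\maketitle

\section{Introduction}

We first recall the work of Huang, Huang and Zheng \cite{HHZ}, which continues that of Kenig, Ponce and Vega \cite{KPV}. They obtained smoothing estimates for dispersive equations from pointwise bounds for
\begin{equation}\label{I}
I(t,x)=\int_{\R^n}e^{i(ta(\xi)+x\cdot\xi)}\psi(\xi)\,d\xi,\quad t\ne0,\ x\in\R^n,
\end{equation}
under hypotheses which force the eigenvalues of the Hessian $Ha$ to have comparable sizes. The integral \eqref{I} is also the Fourier transform of a measure on the graph of $a$. Here we use it for a different problem, in which nothing is assumed about the eigenvalues.

Let $S\subset\R^{n+1}$ be a $C^\infty$ hypersurface with surface measure $\sigma$ and Gaussian curvature $K$, and let $0\le\omega\in C_c^\infty(S)$. For $\gamma\ge0$ and continuous $f$, put
\begin{equation}\label{M}
d\mu=|K|^\gamma\omega\,d\sigma,\qquad \M_\gamma f(y)=\sup_{r>0}\int|f(y-rz)|\,d\mu(z).
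\end{equation}
For the sphere, $\M_0$ is bounded on $L^p$ if and only if $p>\frac{n+1}n$, by Stein \cite{St} for $n\ge2$ and Bourgain \cite{B} for $n=1$. See Greenleaf \cite{Gre} for other hypersurfaces with $K\neq0$. When $K$ has zeros, $\M_0$ may be unbounded for all finite $p$. Sogge and Stein \cite{SS} introduced the factor $|K|^\gamma$ to repair this. They proved that
\begin{equation}\label{decay}
|\hat\mu(\zeta)|\le C|\zeta|^{-n/2}
\end{equation}
for $\gamma=2n$, and deduced that $\M_0$ is bounded for $p$ above some finite $p_0$ if $K$ has no zero of infinite order. Two questions arise. Which $\gamma$ restore the whole range $p>\frac{n+1}n$? How does $p_0$ depend on the order of vanishing of $K$? For $n\ge2$, the closest result we know on the first question is due to Lee and Oh \cite{LO}:

\begin{theorem}\label{th0}
Let $2\le n\le4$, and let $S$ be the graph of a convex analytic function of finite type. Then $\M_{1/(n+1)}$ is bounded on $L^p$ for $p>\frac{n+1}n$. The power $\frac1{n+1}$ cannot be lowered.
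\end{theorem}

Our main result, Theorem \ref{th1}, shows that the same conclusion holds for every $n\ge2$ and every smooth $S$. Convexity, analyticity and finite type are all unnecessary. It also gives the exact range of $p$, over the class of smooth hypersurfaces, for each $\gamma>0$. For the second question it gives
\[
p_0=1+\frac{m+1}{n}
\]
when $K$ vanishes to order at most $m$, and this is best possible whenever $n$ divides $m+1$.

The earlier results on $\M_\gamma$ for $n\geq 2$ come from \eqref{decay} by interpolation, and the power $\frac1{n+1}$ corresponds to \eqref{decay} with $\gamma=\frac12$. For convex hypersurfaces of finite type, \eqref{decay} was studied by Cowling and Mauceri \cite{CM} and by Cowling, Disney, Mauceri and M\"uller \cite{CDMM}. In the setting of Theorem \ref{th0}, the value $\gamma=\frac12$ is reached in \cite{LO}, with a logarithmic loss if $n=4$. This route is closed in general. Estimate \eqref{decay} with $\gamma=\frac12$ fails for some convex analytic $S$ when $n\ge5$ \cite{CDMM}, and without convexity it fails for every $n\ge2$ (see Example \ref{ex1}, and compare Gressman \cite{Gr}).

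For plane curves the two questions were treated by Marletta \cite{Ma} and Iosevich \cite{Io}. There is also a large literature on $\M_0$ for special classes of $S$, where finer invariants than $K$ are used. We refer to \cite{NSeW,ISS} for convex hypersurfaces, to \cite{IKM,BDIM} for surfaces in $\R^3$, and to \cite{IT} for hypersurfaces in $\R^4$ with vanishing curvature.

Our argument has some resemblance to the two-parameter scheme of \cite{HHZ}. In that scheme, where $\nabla a+x/t$ is large one integrates by parts. The remaining region is rescaled and cut into pieces on which a lower bound for $\det Ha$ and upper bounds for the entries of $Ha$ control every eigenvalue. Our argument differs in two ways. First, the entries are replaced by the minors of all orders, so that the eigenvalues may have unrelated sizes. Second, dilations are replaced by affine maps, and the cutting is repeated. Every resulting piece satisfies the stationary phase bound. These bounds cannot be summed, but the volumes of the pieces lie in $\ell^\alpha$ for every $\alpha>\frac{n-1}{n+1}$, and this is exactly what is needed at the exponent $\frac{n+1}n$.

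The covering behind the number $\frac{n-1}{n+1}$ is the one in Oberlin's affine dimension \cite{Ob}. Repeated affine normalization of a polynomial near its degenerate set, and the passage from polynomial to smooth surfaces, were used for decoupling and restriction in $\R^3$ by Li and Yang \cite{LY} and Li \cite{Li}.

Section 2 contains two lemmas on oscillatory integrals. In Subsection 3.1 we prove Theorem \ref{th1} and give two examples showing its sharpness. In Subsection 3.2 we answer the two questions above, and record estimates for polynomial phases that are uniform in the coefficients.

From now on $n\ge2$, except within Lemma \ref{lm1}. We write $Q_r=[-r,r]^n$ and $Q=Q_1$, and $\|P\|=\max_Q|P|$ for a polynomial $P$. The norm of a Fourier multiplier on $L^q(\R^{n+1})$ is denoted by $\|\cdot\|_{(q)}$, and $L^q_s$ is the Bessel potential space. A zeroth power always equals $1$.

\section{Oscillatory integrals}

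The point of the first lemma is that its constants do not depend on the ratios $\lambda_i/\lambda_j$.

\begin{lemma}\label{lm1}
Let $n\ge1$, $r_0>0$, $A_0,A_1,\ldots\ge1$ and $\lambda_1\ge\dots\ge\lambda_n>0$. Let $\Phi\in C^\infty(Q_{r_0})$ be real valued. Suppose that for $1\le j\le n$, every $j\times j$ minor $\Delta$ of $H\Phi$, and the upper left $j\times j$ minor $\Delta_j$, satisfy
\begin{equation}\label{minors}
|\partial^\nu\Delta|\le A_{|\nu|}\lambda_1\cdots\lambda_j\ \text{ for all }\nu,\qquad|\Delta_j|\ge A_0^{-1}\lambda_1\cdots\lambda_j
\end{equation}
on $Q_{r_0}$. Then there are $r\in(0,r_0)$ and $C$, depending only on $n$, $r_0$ and the $A_k$, such that for all smooth $\psi$ supported in $Q_r$,
\begin{equation}\label{sp}
\Big|\int e^{i\Phi}\psi\,d\xi\Big|\le C(\lambda_1\cdots\lambda_n)^{-1/2}\|\psi\|_{C^n}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $n$. If $\lambda_1\le1$ the estimate is trivial, so let $\lambda_1>1$. Put $F=\lambda_1^{-1}\partial_1\Phi$. By \eqref{minors} with $j=1$, all derivatives of $F$ of positive order are bounded, $|\partial_kF|\le A_0$, and $|\partial_1F|\ge A_0^{-1}$. Taking complex conjugates if necessary, we assume $\partial_1F>0$. Let $r_1=r_0/(6nA_0^2)$. We shall take $r\le r_1$.

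{\bf Step 1: The case $|F(0)|\ge2nA_0r_1$.} Here $|F|\ge nA_0r_1$ on $Q_{r_1}$, so $1/F$ and its derivatives are bounded there. Integrating by parts $n$ times in $\xi_1$ gives the bound $C\lambda_1^{-n}\|\psi\|_{C^n}$. This implies \eqref{sp}, because $\lambda_1>1$ is the largest of the $\lambda_j$.

{\bf Step 2: The case $|F(0)|<2nA_0r_1$.} Write $\xi=(\xi_1,\xi')$. For $\xi'\in[-r_1,r_1]^{n-1}$ we have $|F(0,\xi')|\le3nA_0r_1$. Hence $F(\cdot,\xi')$ has a unique zero $g(\xi')$, and $|g|\le r_0/2$. Implicit differentiation shows that the derivatives of $g$ are bounded. Set $\Phi_1(\xi')=\Phi(g(\xi'),\xi')$. For $|g+s|\le r_0$, Taylor's formula gives
\[
\Phi(g+s,\xi')=\Phi_1(\xi')+\lambda_1s^2b(s,\xi'),\qquad b=\int_0^1(1-u)\,\partial_1F(g+us,\xi')\,du.
\]
The function $b$ has bounded derivatives, and $(2A_0)^{-1}\le b\le A_0$. Let $y=sb^{1/2}$. Since $2y\,\partial_sy=F(g+s,\xi')$ and $F(g+s,\xi')/s\ge A_0^{-1}$, the derivative $\partial_sy$ is bounded below by a positive constant. Thus $\xi\mapsto(y,\xi')$ is a diffeomorphism whose inverse has bounded derivatives, and
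\[
\int e^{i\Phi}\psi\,d\xi=\int e^{i\Phi_1(\xi')}\psi_1(\xi')\,d\xi',\qquad
\psi_1(\xi')=\int e^{i\lambda_1y^2}\psi(\xi_1(y,\xi'),\xi')\,\frac{\partial\xi_1}{\partial y}\,dy.
\]
The function $\psi_1$ is supported in $[-r,r]^{n-1}$. Differentiating under the integral and applying van der Corput's lemma, we get
\[
\|\psi_1\|_{C^{n-1}}\le C\lambda_1^{-1/2}\|\psi\|_{C^n}.
\]
This finishes the case $n=1$.

If $n>1$, then for $k,l\ge2$,
\[
\partial_k\partial_l\Phi_1=\Big(\partial_k\partial_l\Phi-\frac{\partial_1\partial_k\Phi\;\partial_1\partial_l\Phi}{\partial_1^2\Phi}\Big)(g(\xi'),\xi').
\]
By row reduction, the minor of $H\Phi_1$ with rows $J$ and columns $J'$ equals the minor of $H\Phi$ with rows $\{1\}\cup J$ and columns $\{1\}\cup J'$, divided by $\partial_1^2\Phi$. Therefore $\Phi_1$ satisfies \eqref{minors} on $[-r_1,r_1]^{n-1}$ with the numbers $\lambda_2,\dots,\lambda_n$, and with constants independent of $r$. The induction hypothesis now determines $r$ and gives \eqref{sp}.
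\end{proof}

The next lemma reduces an arbitrary polynomial phase to this situation.

\begin{lemma}\label{lm2}
Let $d\ge2$, $\gamma\ge0$ and $\frac{n-1}{n+1}<\alpha<1$. Let $a$ be a real polynomial of degree at most $d$ with $\det Ha\not\equiv0$. There are at most countably many smooth functions $\varphi_w\ge0$ and numbers $\kappa_w>0$ such that\\
i) $\sum_w\varphi_w=1$ almost everywhere, and $\sum_w\big(\int_Q\varphi_w\big)^\alpha\le C$;\\
ii) $C^{-1}\kappa_w\le|\det Ha|\le\kappa_w$ on $Q\cap\supp\varphi_w$;\\
iii) for all smooth $\psi$ supported in $Q$, all $t\ne0$ and all $x\in\R^n$,
\begin{equation}\label{piece}
\Big|\int e^{i(ta(\xi)+x\cdot\xi)}|\det Ha|^\gamma\varphi_w\psi\,d\xi\Big|\le C\kappa_w^{\gamma-\frac12}|t|^{-\frac n2}\|\psi\|_{C^n}.
\end{equation}
The constant $C$ depends only on $n$, $d$, $\gamma$ and $\alpha$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the compact set of real polynomials $h$ of degree at most $n^2d$ with $\|h\|=1$.

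{\bf Step 1: Estimates away from an algebraic set.} For $1\le j\le n$, choose a $j\times j$ minor $P_j$ of $Ha$ of largest norm, and put $\Lambda_j=\|P_j\|>0$. Let
\[
h_0=\prod_{j=1}^n\Lambda_j^{-1}P_j,\qquad h_a=h_0/\|h_0\|\in\mathcal P.
\]
A product of nonzero polynomials is nonzero, so compactness gives $\|h_0\|\ge c=c(n,d)>0$. For $\delta\in(0,1)$ put $\Omega=\{\xi\in Q;\ |h_a(\xi)|\ge\delta\}$. Each factor of $h_0$ has modulus at most $1$ on $Q$, and hence
\begin{equation}\label{lower}
|P_j|\ge c\delta\Lambda_j\quad\text{on }\Omega,\qquad1\le j\le n.
\end{equation}
We claim that if $\supp\psi\subset\Omega$, then the integral \eqref{I} satisfies
\begin{equation}\label{good}
|I(t,x)|\le C(n,d,\delta)\,\|\det Ha\|^{-\frac12}|t|^{-\frac n2}\|\psi\|_{C^n}.
\end{equation}

Fix $\eta\in\Omega$. Choose an orthogonal matrix $O$ such that $O^THa(\eta)O$ is diagonal, with entries of moduli $\lambda_1\ge\dots\ge\lambda_n$. No $j\times j$ minor of $Ha(\eta)$ exceeds $\lambda_1\cdots\lambda_j$ in modulus, so \eqref{lower} gives $\lambda_1\cdots\lambda_j\ge c\delta\Lambda_j$. Consider
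\[
\Phi(\xi)=ta(\eta+O\xi)+x\cdot(\eta+O\xi).
\]
By the Cauchy--Binet formula, the $j\times j$ minors of $H\Phi$ are polynomials of bounded degree with coefficients $O(|t|^j\Lambda_j)$. The upper left one has modulus $|t|^j\lambda_1\cdots\lambda_j$ at the origin, and so at least half of this on a cube $Q_{r_0}$ with $r_0=r_0(n,d,\delta)$. Thus Lemma \ref{lm1} applies with the numbers $|t|\lambda_j$. It proves \eqref{good} for amplitudes supported in a ball about $\eta$ of radius $r(n,d,\delta)$. A partition of unity at this scale proves the claim.

{\bf Step 2: Covering the algebraic set.} By a contraction we mean an invertible affine map $T$ of $\R^n$ whose linear part has norm at most $\frac12$. We write $|T|$ for the modulus of its determinant. We claim that there are $\delta,C_1>0$, depending only on $n,d,\alpha$, with the following property. For each $h\in\mathcal P$ there are contractions $S_1,\dots,S_J$, $J\ge0$, and smooth functions $\chi_0,\dots,\chi_J\ge0$ with sum $1$ on $\R^n$, such that $\|\chi_i\|_{C^n}\le C_1$ for all $i$, and
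\begin{equation}\label{cover}
\sum_{i=1}^J|S_i|^\alpha\le\frac12,\qquad\supp\chi_i\subset S_iQ\ \ (i\ge1),\qquad|h|\ge\delta\ \text{ on }Q\cap\supp\chi_0.
\end{equation}

First fix $h$, and let $Z=\{\xi\in Q;\ h(\xi)=0\}$. If $h$ vanishes to order $k$ at $\xi$, then some derivative $g$ of $h$ of order $k-1$ has $g(\xi)=0$ and $\nabla g(\xi)\ne0$. So $Z$ lies in a countable union of compact pieces $Z_1,Z_2,\ldots$ of smooth hypersurfaces. For small $\rho$, each $Z_l$ is covered by the interiors of $O(\rho^{-(n-1)})$ tangent boxes with sides $\rho,\dots,\rho,O(\rho^2)$, where the constants depend on $Z_l$. The $\alpha$-th powers of their volumes add up to
\[
O\big(\rho^{(n+1)\alpha-(n-1)}\big),
\]
which tends to $0$ with $\rho$. Choose $\rho=\rho_l$ so small that this sum is at most $2^{-l-1}$ and the boxes are images of $Q$ under contractions. Since $Z$ is compact, it is covered by the interiors of finitely many of the boxes, say $S_1Q,\dots,S_JQ$.

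Take smooth $\chi_i\ge0$ supported in $S_iQ$, whose sum is at most $1$ and equals $1$ near $Z$, and let $\chi_0=1-\sum_{i\ge1}\chi_i$. Then $|h|\ge2\delta_h$ on $Q\cap\supp\chi_0$ for some $\delta_h\in(0,1)$. The same $S_i$ and $\chi_i$ satisfy \eqref{cover}, with $\delta=\delta_h$, for every $h'$ with $\|h'-h\|<\delta_h$. Finitely many of these neighborhoods cover $\mathcal P$, and the claim follows.

{\bf Step 3: Iteration.} We define affine maps $T_w$ and functions $\theta_w,\varphi_w$, indexed by finite words $w$. For the empty word let $T_w$ be the identity and $\theta_w=1$. Given $T_w$ and $\theta_w$, apply Step 2 to $h=h_{a\circ T_w}$, and set
\[
\varphi_w=\theta_w\cdot(\chi_0\circ T_w^{-1}),\qquad T_{wi}=T_wS_i,\qquad\theta_{wi}=\theta_w\cdot(\chi_i\circ T_w^{-1}),\quad1\le i\le J.
\]
Then $\theta_w=\varphi_w+\sum_i\theta_{wi}$, and $\supp\theta_w\subset T_wQ$ for nonempty $w$. By \eqref{cover}, the words of length $l$ satisfy
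\[
\sum_{|w|=l}|T_w|\le\sum_{|w|=l}|T_w|^\alpha\le2^{-l}.
\]
So the decreasing sequence $\sum_{|w|=l}\theta_w=1-\sum_{|w|<l}\varphi_w$ tends to $0$ almost everywhere. Since $\int_Q\varphi_w\le2^n|T_w|$, this proves i).

Put $\kappa_w=\|(\det Ha)\circ T_w\|$. The set $T_w^{-1}(Q\cap\supp\varphi_w)$ lies in the set $\Omega$ that Step 1 attaches to $a\circ T_w$. Hence ii) follows from \eqref{lower} with $j=n$.

If $|w|=l$, then $\varphi_w\circ T_w$ is a product of $l+1$ factors with values in $[0,1]$. For $0\le j\le l$, the $j$-th factor is a cutoff from Step 2 composed with $j$ contractions, so its derivatives of orders $1,\dots,n$ are $O(C_12^{-j})$. By Leibniz' rule, $\|\varphi_w\circ T_w\|_{C^n}$ is bounded independently of $w$. The polynomial $\kappa_w^{-1}(\det Ha)\circ T_w$ has norm $1$ and is bounded away from $0$ on $\Omega$. Consequently
\[
\tilde\psi=\big(\kappa_w^{-\gamma}|\det Ha|^\gamma\varphi_w\psi\big)\circ T_w
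\]
is smooth, is supported in $\Omega$, and satisfies $\|\tilde\psi\|_{C^n}\le C\|\psi\|_{C^n}$. We change variables by $T_w$ and use \eqref{good}. Since $\|\det H(a\circ T_w)\|=|T_w|^2\kappa_w$, the left side of \eqref{piece} is at most
\[
C\kappa_w^\gamma|T_w|\,\big(|T_w|^2\kappa_w\big)^{-\frac12}|t|^{-\frac n2}\|\psi\|_{C^n}.
\]
This proves iii).
\end{proof}

\begin{remark}
Lemma \ref{lm2} is false for $0<\alpha<\frac{n-1}{n+1}$. Otherwise the proof of Proposition \ref{poly}\,i) below would apply with some $q\in(2,n+1)$, and this contradicts \eqref{slow} in Example \ref{ex1}.
\end{remark}

\section{Main results and applications}

\subsection{Main results}
Summing the pieces of Lemma \ref{lm2} in a multiplier norm gives the following theorem. Its hypothesis \eqref{beta} is empty when $\beta=0$.

\begin{theorem}\label{th1}
Let $S\subset\R^{n+1}$ be a smooth hypersurface, and let $\mu$ and $\M_\gamma$ be as in \eqref{M}. Suppose that $\beta,\gamma\ge0$, $\beta+\gamma>0$, and
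\begin{equation}\label{beta}
\int_S|K|^{-\beta}\omega\,d\sigma<\infty.
\end{equation}
Put
\[
q_0=\max\Big\{n+1,\ \frac{1+(n+1)\beta}{\beta+\gamma}\Big\}.
\]
i) If $q_0\le q<\infty$ and $s<\frac nq$, then $\|f*\mu\|_{L^q_s}\le C\|f\|_{L^q}$.\\
ii) If $p>\frac{q_0}n$, then $\|\M_\gamma f\|_{L^p}\le C\|f\|_{L^p}$.
\end{theorem}

\begin{proof}
After a partition of unity and a rotation, $S$ is the graph of a function $a\in C^\infty(\R^n)$. On it $|K|=|\det Ha|(1+|\nabla a|^2)^{-(n+2)/2}$. So we may assume that
\begin{equation}\label{graph}
\int f\,d\mu=\int f(\xi,a(\xi))|\det Ha|^\gamma\psi\,d\xi,\qquad\int|\det Ha|^{-\beta}|\psi|\,d\xi<\infty,
\end{equation}
with $\psi\in C_c^\infty(\R^n)$. In Steps 1--3 we prove, without any assumption on the sign of $\psi$, that
\begin{equation}\label{dyadic}
\|\hat\mu\,\phi(\cdot/\lambda)\|_{(q)}\le C\lambda^{-\frac nq+\epsilon},\qquad\lambda\ge1,
\end{equation}
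for all $\phi\in C_c^\infty(\R^{n+1}\setminus\{0\})$, $q_0<q<\infty$ and $\epsilon>0$. Recall that
\begin{equation}\label{mono}
\|\cdot\|_{(p)}\le\|\cdot\|_{(q)}\quad\text{if }q'\le p\le q.
\end{equation}
Hence \eqref{dyadic} then holds for $q=q_0$ as well, and i) follows by summing over dyadic $\lambda$. Since $n/q<1$, contributions of size $O(\lambda^{-1})$ will be harmless.

{\bf Step 1: Reduction to polynomials.} Let $\ell=\lambda^{-\epsilon/(2n)}$. By a partition of unity, $\psi$ is a sum of $O(\ell^{-n})$ functions $\psi_0$, each supported in a cube $\xi_0+Q_\ell$, with $|\psi_0|\le|\psi|$ and $\|\psi_0\|_{C^n}\le C\ell^{-n}$. It suffices to bound the contribution of each $\psi_0$ to \eqref{dyadic} by $C\ell^{-n}\lambda^{-n/q}$.

Let $P$ be the Taylor polynomial of $a$ at $\xi_0$ of degree $d$. Its coefficients are bounded independently of $\xi_0$ and $\lambda$, and
\begin{equation}\label{taylor}
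|a-P|+|\det Ha-\det HP|\le\tau:=C_d\,\ell^{d-1}\quad\text{on }\xi_0+Q_\ell.
\end{equation}
Let $\gamma_1=\min\{\gamma,1\}$ if $\gamma>0$, and $\gamma_1=1$ if $\gamma=0$. Fix $d$, independently of $\lambda$, so large that $\lambda\tau+\tau^{\gamma_1}+\tau^{\beta+\gamma}\le C\lambda^{-1}$. Define a measure $\nu$ by
\[
\int f\,d\nu=\int f(\xi,P(\xi))W(\xi)\,d\xi,\qquad W=|\det HP|^\gamma\psi_0.
\]
The kernel of $\phi(\cdot/\lambda)$ has $L^1$ norm $O(1)$, and its gradient has $L^1$ norm $O(\lambda)$. By \eqref{taylor}, replacing our part of $\mu$ by $\nu$ changes the convolution kernel by $O(\lambda\tau+\tau^{\gamma_1})$ in $L^1$. It remains to estimate $\hat\nu\,\phi(\cdot/\lambda)$.

Denote the frequency variable by $\zeta=(x,t)$. Let $N\ge1$ be a bound for $|\nabla P|$ on $\xi_0+Q_\ell$, independent of $\xi_0$ and $\lambda$. Split $\phi=\phi_1+\phi_2$ smoothly, so that $|x|\ge2N|t|$ on $\supp\phi_1$ and $|x|\le3N|t|$ on $\supp\phi_2$.

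{\bf Step 2: Estimates for $\phi_1$.} On each line parallel to a coordinate axis, $|\det HP|^\gamma$ is locally absolutely continuous and has a bounded number of intervals of monotonicity. It is also bounded on our cube. Therefore $\|W\|_{L^1}+\|\nabla W\|_{L^1}\le C\ell^{-n}$. With $\Psi=x\cdot\xi+tP(\xi)$, one integration by parts gives
\[
\hat\nu(x,t)=-i\int e^{-i\Psi}\,\big(V\cdot\nabla W+W\operatorname{div}_\xi V\big)\,d\xi,\qquad V=\frac{x+t\nabla P(\xi)}{|x+t\nabla P(\xi)|^2},
\]
for $|x|\ge2N|t|$, $x\neq0$. For fixed $\xi$, the factor $e^{-i\Psi}$ is the symbol of a translation. The functions $V$ and $\operatorname{div}_\xi V$ are smooth and homogeneous of degree $-1$ in $(x,t)$ on this cone, uniformly in $\xi$. By Minkowski's inequality,
\[
\|\hat\nu\,\phi_1(\cdot/\lambda)\|_{(q)}\le C\ell^{-n}\lambda^{-1}.
\]

{\bf Step 3: Estimates for $\phi_2$.} Where $|\det HP|\le\tau$ we have $|\det Ha|\le2\tau$. Thus \eqref{graph} gives
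\begin{equation}\label{small}
\int_{|\det HP|\le\tau}|W|\,d\xi\le C\tau^{\beta+\gamma}\le C\lambda^{-1}.
\end{equation}
In particular we may assume $\det HP\not\equiv0$. Since $q>q_0$, there is $q_1\in(n+1,q)$ with $\gamma q+\beta(q-q_1)\ge1$. Put $\alpha=1-2/q_1$ and $\vartheta=q_1/q$. Then
\begin{equation}\label{exps}
\alpha>\frac{n-1}{n+1},\qquad1-\frac2q=(1-\vartheta)+\alpha\vartheta,\qquad\gamma-\frac1q\ge-\beta(1-\vartheta).
\end{equation}

Apply Lemma \ref{lm2} to $P$ on the cube $\xi_0+Q$. Write $\nu=\sum_w\nu_w$, where $\nu_w$ has density $\varphi_wW$, and let $v_w=\int\varphi_w|\psi_0|$. By \eqref{small} we may discard all $w$ with $\kappa_w\le\tau$. We also discard those with $v_w=0$. For the remaining $w$, Lemma \ref{lm2}\,ii) and \eqref{taylor} show that $\kappa_w\le C$, and that $|\det Ha|\le2\kappa_w$ on $\supp(\varphi_w\psi_0)$. Hence, by \eqref{graph} and Lemma \ref{lm2}\,i),
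\begin{equation}\label{sums}
\sum_w\kappa_w^{-\beta}v_w\le C,\qquad\sum_wv_w^\alpha\le C.
\end{equation}

On the support of $\phi_2(\cdot/\lambda)$ we have $|t|\ge c\lambda$. So \eqref{piece} and the total variation of $\nu_w$ give, respectively,
\[
\|\hat\nu_w\phi_2(\cdot/\lambda)\|_{(2)}\le C\ell^{-n}\kappa_w^{\gamma-\frac12}\lambda^{-\frac n2},\qquad\|\hat\nu_w\phi_2(\cdot/\lambda)\|_{(\infty)}\le C\kappa_w^\gamma v_w.
\]
By the Riesz--Thorin theorem,
\begin{equation}\label{RT}
\|\hat\nu_w\phi_2(\cdot/\lambda)\|_{(q)}\le C\ell^{-n}\lambda^{-\frac nq}\kappa_w^{\gamma-\frac1q}v_w^{1-\frac2q}.
\end{equation}
Finally \eqref{exps}, \eqref{sums} and H\"older's inequality yield
\[
\sum_w\kappa_w^{\gamma-\frac1q}v_w^{1-\frac2q}\le C\Big(\sum_w\kappa_w^{-\beta}v_w\Big)^{1-\vartheta}\Big(\sum_wv_w^\alpha\Big)^\vartheta\le C.
\]
This proves \eqref{dyadic}, and with it i).

{\bf Step 4: Proof of ii) for $\gamma=\frac1{n+1}$ and $\beta=0$.} Now $q_0=n+1$ and $\psi\ge0$. The $L^\infty$ bound is trivial, so we may assume $\frac{n+1}n<p\le2$. Fix $s$ with $\frac1p<s<\frac n{n+1}$. Take a Littlewood--Paley decomposition $1=\phi_0+\sum_{k\ge1}\phi(2^{-k}\cdot)$, and put $\mathfrak m_0=\hat\mu\phi_0$ and $\mathfrak m_k=\hat\mu\,\phi(2^{-k}\cdot)$. The partial derivatives of $\hat\mu$ are constant multiples of Fourier transforms of measures of the form \eqref{graph}, with $\xi_j\psi$ or $a\psi$ in place of $\psi$. So \eqref{dyadic} with $q=n+1$, together with \eqref{mono}, gives
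\[
\|\mathfrak m_k\|_{(p)}+2^{-k}\|\zeta\cdot\nabla\mathfrak m_k\|_{(p)}\le C2^{-ks},\qquad k\ge1.
\]

Let $A_r$ and $A_r^k$ be the operators with symbols $\hat\mu(r\zeta)$ and $\mathfrak m_k(r\zeta)$. For $l\in\mathbb Z$, let $G_lf$ and $G_l^kf$ be the suprema of $|A_rf|$ and $|A_r^kf|$ over $2^l\le r\le2^{l+1}$. The elementary inequality
\[
\sup_{1\le r\le2}|F(r)|^p\le C2^k\int_1^2\big(|F|^p+2^{-kp}|F'|^p\big)\,dr
\]
and scaling imply
\begin{equation}\label{local}
\|G_l^kf\|_{L^p}\le C2^{-k(s-\frac1p)}\|f\|_{L^p},\qquad k\ge1.
\end{equation}
Also $\sup_lG_l^0f\le Cf^*$, where $f^*$ is the Hardy--Littlewood maximal function.

To combine the scales we use the bootstrap argument of Nagel, Stein and Wainger \cite{NSW}. Fix $L\geq1$, and let $B$ be the norm of $\max_{|l|\le L}G_l$ on $L^p$. It is finite by \eqref{local}, and by monotone convergence it also applies to nonnegative lower semicontinuous functions. Since $\mu\ge0$, for any functions $g_l$ we have
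\[
G_l^kg_l\le CG_l(g^*),\qquad g=\max_{|l|\le L}|g_l|.
\]
So the map $(g_l)_{|l|\le L}\mapsto(G_l^kg_l)_{|l|\le L}$ has norm at most $CB$ on $L^p(\ell^\infty)$. By \eqref{local} it has norm at most $C2^{-k(s-1/p)}$ on $L^p(\ell^p)$. Linearizing the suprema and interpolating, we bound its norm on $L^p(\ell^2)$ by $C2^{-k(sp-1)/2}B^{1-p/2}$.

We have $G_l^kf=G_l^kg_l$, where $g_l$ is a smooth Littlewood--Paley projection of $f$ to frequencies of size $2^{k-l}$. The Littlewood--Paley inequality and summation in $k$ therefore give
\[
B\le C+CB^{1-\frac p2}.
\]
Thus $B$ is bounded independently of $L$, and we let $L\to\infty$.

{\bf Step 5: Proof of ii) in general.} Put $\varrho=q_0/(n+1)\ge1$. If $\varrho=1$, then $\gamma\ge\frac1{n+1}$, and Step 4 applies because $K$ is bounded on $\supp\omega$. If $\varrho>1$, the definition of $q_0$ says that
\[
\gamma=\frac1{(n+1)\varrho}-\frac\beta{\varrho'}.
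\]
H\"older's inequality and \eqref{beta} then give $\M_\gamma f\le C\big(\M_{1/(n+1)}|f|^\varrho\big)^{1/\varrho}$. Since $p/\varrho>\frac{n+1}n$, Step 4 finishes the proof.
\end{proof}

We test the theorem on the graphs of
\begin{equation}\label{model}
a(\xi)=1+g(u),\qquad u=\xi_n+\tfrac12(\xi_1^2+\dots+\xi_{n-1}^2),
\end{equation}
where $g$ is smooth, $g(0)=0$, and $\omega>0$ at the point above $\xi=0$. Row reduction gives $\det Ha=g''(u)g'(u)^{n-1}$. For $p>1$, let
\[
f(y)=|y_{n+1}|^{-\frac1p}\big(\log(1/|y_{n+1}|)\big)^{-1}\quad\text{if }|y'|<3,\ |y_{n+1}|<\tfrac12,
\]
and $f=0$ elsewhere, where $y=(y',y_{n+1})$. This function belongs to $L^p$ and is an increasing limit of continuous functions. If $|y'|\le1$ and $1\le y_{n+1}\le2$, we take $r=y_{n+1}$ in \eqref{M}. It follows that $\M_\gamma$ is unbounded on $L^p$ whenever
\begin{equation}\label{test}
\int_0^c\frac{|g''(u)g'(u)^{n-1}|^\gamma}{|g(u)|^{1/p}\log(1/|g(u)|)}\,du=\infty\quad\text{for all small }c>0.
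\end{equation}

\begin{example}\label{ex1}
Let $g(u)=u^k$ with an integer $k\ge2$. Then $\det Ha$ is a nonzero constant times $u^m$, where $m=n(k-1)-1$. So \eqref{beta} holds for $\beta<1/m$, and
\[
q_0\to\max\Big\{n+1,\ \frac{nk}{1+m\gamma}\Big\}\quad\text{as }\beta\to\frac1m.
\]
On the other hand, \eqref{test} holds for $1<p\le k/(1+m\gamma)$. Thus the second term in $q_0$ is sharp in Theorem \ref{th1}\,ii) for these hypersurfaces. The first term is sharp for the sphere.

Now let $k$ be even. We have $\hat\mu(0,t)=e^{-it}\int e^{-itu^k}|u|^{m\gamma}b(u)\,du$, with $b\in C_c^\infty(\R)$ and $b(0)>0$. The classical asymptotic formula for this integral gives
\begin{equation}\label{slow}
|\hat\mu(0,t)|\sim c\,t^{-\frac{1+m\gamma}k}\quad\text{as }t\to+\infty,\qquad c>0.
\end{equation}
Fourier multipliers are bounded functions, so the conclusion of Theorem \ref{th1}\,i) requires $q\ge nk/(1+m\gamma)$. For $\gamma=1/q$ this reads $q\ge n+1$. In particular, taking $q=2$, we see that \eqref{decay} fails for $\gamma=\frac12$.
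\end{example}

\begin{example}\label{ex2}
Given $\gamma>0$, choose an integer $k\ge2$ with $(k+1)(n+1)\gamma\ge2$. Let $g(u)=e^{-1/u}\sin(u^{-k})$ for $u>0$, and $g(u)=0$ for $u\le0$. Consider the small $u>0$ at which $|\sin(u^{-k})|$ and $|\cos(u^{-k})|$ are both at least $\frac12$. They fill a fixed proportion of every small dyadic interval, and at these points
\[
|g|\approx e^{-1/u},\qquad|g'|\approx e^{-1/u}u^{-k-1},\qquad|g''|\approx e^{-1/u}u^{-2k-2}.
\]
If $1<p\le\frac1{n\gamma}$, the integrand in \eqref{test} is there at least $cu^{1-(k+1)(n+1)\gamma}\ge cu^{-1}$. Hence $\M_\gamma$ is unbounded on $L^p$.
\end{example}

\subsection{Maximal averages and smoothing effects}
We can now answer the two questions of the Introduction.

\begin{corollary}\label{cor1}
Let $\gamma>0$ and $1<p<\infty$. Then $\M_\gamma$ is bounded on $L^p(\R^{n+1})$ for every smooth hypersurface $S$ and every $\omega$ if and only if
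\[
p>\max\Big\{\frac{n+1}n,\ \frac1{n\gamma}\Big\}.
\]
\end{corollary}

\begin{proof}
Sufficiency is Theorem \ref{th1}\,ii) with $\beta=0$. Necessity follows from the sphere \cite{St} and Example \ref{ex2}.
\end{proof}

\begin{corollary}\label{cor2}
Let $m\ge1$. Suppose that at each point of $\supp\omega$ some derivative of $K$ of order at most $m$ is nonzero. Then $\M_0$ is bounded on $L^p$ for
\[
p>1+\frac{m+1}n,
\]
and convolution with $\omega\,d\sigma$ maps $L^q$ to $L^q_s$ for $n+1+m<q<\infty$ and $s<n/q$. If $n$ divides $m+1$, there is such a hypersurface for which $\M_0$ is unbounded at $p=1+\frac{m+1}n$.
\end{corollary}

\begin{proof}
In local coordinates near each point, some directional derivative of $K$ of order at most $m$ is bounded away from zero. The one-dimensional sublevel set estimate gives $\sigma(\supp\omega\cap\{|K|\le\tau\})\le C\tau^{1/m}$. So \eqref{beta} holds for all $0<\beta<1/m$, and we apply Theorem \ref{th1} with $\gamma=0$ and $q_0=n+1+1/\beta$. The last statement is Example \ref{ex1} with $k=1+\frac{m+1}n$.
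\end{proof}

Finally we return to polynomial phases, as in \cite{KPV}. Here no Taylor approximation is needed. The loss $\lambda^\epsilon$ disappears, and the constants do not depend on the coefficients. We write $D=-i\nabla$.

\begin{proposition}\label{poly}
Let $a$ be a real polynomial of degree at most $d$, and let $\psi$ be smooth and supported in $Q$.\\
i) Let $n+1<q<\infty$ and $\phi\in C_c^\infty(\R\setminus\{0\})$. Define $\mu$ by the first formula in \eqref{graph}, with $\gamma=1/q$. Then
\[
\|\hat\mu(x,t)\phi(t/\lambda)\|_{(q)}\le C\lambda^{-\frac nq}\|\psi\|_{C^n},\qquad\lambda>0.
\]
ii) Let $b>\frac{n-1}2$. For each $\eta\in(0,1)$ there is a smooth $\chi$, with $0\le\chi\le1$ and $\int_Q(1-\chi)\le C\eta$, such that
\[
\big\|e^{ita(D)}\big(|\det Ha|^{\frac12}\chi\psi\big)(D)u_0\big\|_{L^\infty}\le C\eta^{-b}|t|^{-\frac n2}\|\psi\|_{C^n}\|u_0\|_{L^1},\qquad t\ne0.
\]
The constants depend only on $n$, $d$, and on $q,\phi$ or $b$ respectively.
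\end{proposition}

\begin{proof}
We may assume $\det Ha\not\equiv0$. Apply Lemma \ref{lm2}, and put $v_w=\int_Q\varphi_w$. For i), take $\alpha=1-2/q$. As in \eqref{RT}, the piece indexed by $w$ has multiplier norm at most $C\lambda^{-n/q}v_w^\alpha\|\psi\|_{C^n}$, and these bounds are summable.

For ii), take $\alpha=b/(1+b)$, and let $\chi$ be the sum of those $\varphi_w$ with $v_w\ge\eta^{1+b}$. There are at most $C\eta^{-b}$ of them, and each satisfies \eqref{piece} with $\gamma=\frac12$. The other $v_w$ add up to at most $\eta^{(1+b)(1-\alpha)}\sum_wv_w^\alpha\le C\eta$.
\end{proof}

\begin{remark}
Three questions are not decided here: the endpoint $s=n/q$ in Theorem \ref{th1}\,i), restricted weak type bounds at $p=\frac{n+1}n$, and the sharpness of Corollary \ref{cor2} when $n$ does not divide $m+1$. Also, the constant in Lemma \ref{lm2} comes from compactness, so its dependence on the degree is not explicit.
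\end{remark}

\begin{thebibliography}{99}
\bibitem{B} J. Bourgain, Averages in the plane over convex curves and maximal operators, J. Analyse Math. 47 (1986).
\bibitem{BDIM} S. Buschenhenke, S. Dendrinos, I. A. Ikromov and D. M\"uller, Estimates for maximal functions associated to hypersurfaces in $\R^3$ with height $h<2$: Part I, Trans. Amer. Math. Soc. 372 (2019).
\bibitem{CDMM} M. Cowling, S. Disney, G. Mauceri and D. M\"uller, Damping oscillatory integrals, Invent. Math. 101 (1990).
\bibitem{CM} M. Cowling and G. Mauceri, Oscillatory integrals and Fourier transforms of surface carried measures, Trans. Amer. Math. Soc. 304 (1987).
\bibitem{Gre} A. Greenleaf, Principal curvature and harmonic analysis, Indiana Univ. Math. J. 30 (1981).
\bibitem{Gr} P. T. Gressman, Damping oscillatory integrals by the Hessian determinant via Schr\"odinger, Math. Res. Lett. 23 (2016).
\bibitem{HHZ} T. Huang, S. Huang and Q. Zheng, Inhomogeneous oscillatory integrals and global smoothing effects for dispersive equations, arXiv:1612.09072.
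\bibitem{IKM} I. A. Ikromov, M. Kempe and D. M\"uller, Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis, Acta Math. 204 (2010).
\bibitem{IT} I. A. Ikromov and G. Toshpulatov, Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\R^4$ with vanishing Gaussian curvature, arXiv:2602.18163.
\bibitem{Io} A. Iosevich, Maximal operators associated to families of flat curves in the plane, Duke Math. J. 76 (1994).
\bibitem{ISS} A. Iosevich, E. Sawyer and A. Seeger, On averaging operators associated with convex hypersurfaces of finite type, J. Anal. Math. 79 (1999).
\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Oscillatory integrals and regularity of dispersive equations, Indiana Univ. Math. J. 40 (1991).
\bibitem{LO} S. Lee and S. Oh, Damping oscillatory integrals of convex analytic functions, arXiv:2505.15492.
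\bibitem{Li} J. Li, $L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$, arXiv:2210.15015.
\bibitem{LY} J. Li and T. Yang, Decoupling for smooth surfaces in $\R^3$, arXiv preprint (2021).
\bibitem{Ma} G. Marletta, Maximal functions with mitigating factors in the plane, J. London Math. Soc. 59 (1999).
\bibitem{NSeW} A. Nagel, A. Seeger and S. Wainger, Averages over convex hypersurfaces, Amer. J. Math. 115 (1993).
\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, Differentiation in lacunary directions, Proc. Nat. Acad. Sci. U.S.A. 75 (1978).
\bibitem{Ob} D. M. Oberlin, Affine dimension: measuring the vestiges of curvature, Michigan Math. J. 51 (2003).
\bibitem{SS} C. D. Sogge and E. M. Stein, Averages of functions over hypersurfaces in $\R^n$, Invent. Math. 82 (1985).
\bibitem{St} E. M. Stein, Maximal functions. I. Spherical means, Proc. Nat. Acad. Sci. U.S.A. 73 (1976).
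\end{thebibliography}
\end{document}
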